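\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sw}{\mathcal S}
\newcommand{\Res}{\mathcal N}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Silent blow-up for the defocusing nonlinear Schr\"odinger equation in $\R^3$ and $\T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the defocusing Schr\"odinger equation with the supercritical power $p=27$. A flat torus of dimension $d\ge3$ carries solutions that stay uniformly small for arbitrarily long times, with polynomially bounded Sobolev norms, and then blow up, if and only if the torus is irrational. On an irrational three-dimensional torus, every smooth solution is shadowed by solutions that blow up at any prescribed time and place. In $\R^3$, the incoming free waves that lead to blow-up are dense in the energy space.
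\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Historical Background}

This paper concerns the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\p_tu+\Delta u=F(u),\qquad F(u)=|u|^{p-1}u,
\end{equation}
with $p\geq 3$ odd, on Euclidean space or on a flat torus. Mass and energy are conserved and control the $H^1$ norm. The scaling-critical regularity is $s_c=\frac d2-\frac2{p-1}$. In three dimensions, smooth solutions are global up to and including the critical case $s_c=1$, both in $\R^3$ \cite{CKSTT} and on the square torus \cite{IP}. Bourgain \cite{Bou} conjectured that global regularity persists for $s_c>1$.

Tao \cite{Tao} showed that the analogous statement fails for some forced systems. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} then disproved the conjecture for four pairs $(d,p)$ with $d\ge5$, using radial imploding solutions of the compressible Euler equations. Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} removed the radial symmetry for $(d,p)=(8,3)$ and obtained the first periodic singularities. More recently, Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} found exactly self-similar profiles, and radial blow-up in $\R^d$, for $(d,p)=(3,27),(4,9),(5,7)$. An open set of blow-up data on $\T^{12}$, for a large power, is constructed in \cite{OAI}.

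In all these works the initial datum already lies close to the singular profile, and nothing is said about the past of the solution. This leaves two questions. The first is whether a repulsive equation can form a singularity out of dispersed radiation. The second is raised in a remark of \cite{CGSS}: the known periodic singularities are local and do not distinguish rational from irrational tori, and one may ask whether some kind of blow-up does. The arithmetic of the torus is known to affect long time Strichartz estimates \cite{DGG} and the transfer of energy \cite{DG,SW,GG}.

\subsection{Main result}

We answer both questions for $p=27$. In outline:
\begin{enumerate}
\item In $\R^3$ there are solutions that scatter as $t\to-\infty$ and blow up in finite time. Their incoming states are dense in the energy space (\textbf{Theorem \ref{th:R3}}).
\item On every irrational three-dimensional torus, any smooth solution can be made to blow up at any time and place, by a perturbation that is uniformly small until just before that time (\textbf{Theorem \ref{th:irr}}).
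\item On a rational torus, a solution that has been small for a fixed number of periods, with polynomially bounded Sobolev norm, cannot blow up for a long time (\textbf{Theorem \ref{th:rat}}).
\end{enumerate}
Together, the last two statements characterize irrational tori by the way singularities form on them (\textbf{Theorem \ref{th:iff}}).

\subsection{Setup of the problem}

Except in Theorem \ref{th:rat}, we fix
\[
p=27,\qquad q=p-1=26,\qquad a=\tfrac2q=\tfrac1{13},\qquad s_c=\tfrac32-a=\tfrac{37}{26}.
\]
We use the following computer-assisted result of \cite[Theorem 1.1 and Sections 1.2, 2, 3]{BCGS}. There are $\Omega\in\R$ and a smooth radial function $Q$ on $\R^3$, with $Q(0)>0$, such that
\begin{equation}\label{profile}
\Delta Q+\Omega Q+\tfrac i2(aQ+y\cdot\nabla Q)=F(Q),\qquad Q(y)\sim|y|^{-a+2i\Omega}\sum_{j\ge0}c_j|y|^{-2j}\quad\text{as }|y|\to\infty,
\end{equation}
where the expansion holds to every order. Hence
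\[
S(t,x)=|t|^{-a/2+i\Omega}\,Q\big(x/|t|^{1/2}\big)
\]
is a solution of \eqref{NLS}, of infinite energy, for $t<0$. We need no spectral information about $Q$.

We say that a solution \emph{collapses at} $(T,x_0)$ if it is smooth for $t<T$ and $u-c\,\chi_0(x)S(t-T,x-x_0)$ stays bounded as $t\uparrow T$. Here $|c|=1$ and $\chi_0$ is a cut-off equal to $1$ near $x_0$. In that case $(T-t)^{1/26}|u(t,x_0)|\to Q(0)$. A Schwartz solution in $\R^3$ \emph{scatters in the past} if $e^{-it\Delta}u(t)$ converges in $\Sw(\R^3)$ as $t\to-\infty$. The limit is its \emph{incoming state}.

\begin{theorem}\label{th:R3}
Let $g$ be a Schwartz solution of \eqref{NLS} on $(-\infty,T]\times\R^3$ that scatters in the past, and let $x_0\in\R^3$. For every large $N$ there is a Schwartz solution $u$ on $(-\infty,T)\times\R^3$ that scatters in the past, collapses at $(T,x_0)$, and satisfies
\[
\|u(t)-g(t)\|_{L^\infty}\le N^{-1/3},\qquad\|u(t)-g(t)\|_{H^s}\les_g N^{s-s_c}\qquad(t\le T-N^{-3/2},\ 0\le s\le2).
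\]
Consequently, the incoming states of solutions that blow up in finite time are dense in $H^s(\R^3)$ for $0\le s<s_c$, and in particular in $H^1(\R^3)$.
\end{theorem}

Let $\T=\R^d/\mathcal L$ be a flat torus. Choose a basis $k_1,\dots,k_d$ of its frequency lattice $\mathcal L^*$ and put $\Gamma_{ij}=k_i\cdot k_j$. We call $\T$ \emph{rational} if all the ratios $\Gamma_{ij}/\Gamma_{11}$ are rational, and \emph{irrational} otherwise. The torus is rational exactly when $e^{i\tau\Delta}=\mathrm{Id}$ for some $\tau>0$. A rectangular torus is rational when the squares of its sides are commensurable. (The convention in \cite{CGSS} is stated in terms of the sides themselves.)

\begin{theorem}\label{th:irr}
Let $\T$ be an irrational flat torus of dimension three. The following hold along a sequence $N\to\infty$.
\begin{enumerate}
\item[(i)] Let $g$ be any smooth solution of \eqref{NLS} on $[0,T]\times\T$ and let $x_0\in\T$. For $N$ large there is a solution $u$ on $[0,T)\times\T$ that collapses at $(T,x_0)$ and satisfies
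\[
\|u(t)-g(t)\|_{L^\infty}\le N^{-1/200},\qquad\|u(t)-g(t)\|_{H^s}\les_gN^{s-s_c}\qquad(t\le T-N^{-3/2},\ 0\le s\le2).
\]
\item[(ii)] If $g=0$, one can take $T=N^{1/100}$. Then $\|u(t)\|_{L^\infty}\le N^{-1/13}$ and $\|u(t)\|_{H^s}\les_sN^{s-s_c}$ for $t\le T-N^{-3/2}$ and all $s\ge0$.
\end{enumerate}
\end{theorem}

No Diophantine condition is imposed. On rational tori the opposite holds, for every dimension and power.

\begin{theorem}\label{th:rat}
Let $\T$ be a rational flat torus of dimension $d\ge1$, let $p\ge3$ be odd, and let $K>0$. There are $T_0,c,\eta_0>0$ with the following property. Suppose $0<\eta<\eta_0$ and $u$ is a smooth solution of \eqref{NLS} on $[0,T_0]\times\T$ with
\[
\|u(0)\|_{H^d}\le\eta^{-K},\qquad\sup_{0\le t\le T_0}\|u(t)\|_{L^\infty}\le\eta.
\]
Then $u$ extends smoothly to $[0,\eta^{-c}]$, and $|u|\le\eta^{1/2}$ there.
\end{theorem}

We say that a $d$-dimensional torus admits \emph{silent blow-up} if there are $K>0$, sequences $\eta_n\to0$ and $T_n\to\infty$, and smooth solutions $u_n$ on $[0,T_n)$ that become unbounded as $t\uparrow T_n$, such that
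\[
\|u_n(t)\|_{L^\infty}\le\eta_n\quad\text{and}\quad\|u_n(t)\|_{H^d}\le\eta_n^{-K}\qquad\text{for }0\le t\le T_n-1.
\]

\begin{theorem}\label{th:iff}
Let $p=27$ and $d\ge3$. A flat torus of dimension $d$ admits silent blow-up if and only if it is irrational.
\end{theorem}

\begin{remark}
Irrational tori are usually regarded as the more stable ones, because free waves take longer to refocus on them \cite{DGG,DG,SW}. Here the same property allows a singularity to form without warning.
\end{remark}

\begin{remark}
These singularities differ from the dispersive blow-up of \cite{BS}, which is a linear effect of slowly decaying data. Our solutions belong to every $H^s$ before the singular time, and they collapse along the nonlinear profile $Q$.
\end{remark}

\begin{remark}
We point out what is not proved. The power $27$ is the one for which \eqref{profile} is available in three dimensions. Our perturbations are small in $L^\infty$ and in $H^s$ for $s<s_c$, but only bounded in $H^{s_c}$. In $\R^3$ this cannot be improved when $g=0$, by the small data theory. On tori, we do not decide whether data that are small in high Sobolev norms can blow up. We also make no claim that the singular solutions are stable.
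\end{remark}

\subsection{Structure of the proof of Theorems \ref{th:R3}--\ref{th:iff}}

All singular solutions are built backward from the singular time, as in \cite{Merle,BW,CMZ}. Cutting off $S$ gives a Schwartz solution $U_0$ on a short interval. The main difficulty is its past, which is a large data problem for a supercritical equation.

We deal with this by changing the past. At the singular time we add a long beam of frequency $M\gg1$, at distance about $M$ from the singularity. Backward in time the beam runs through $U_0$ and acts on it as a potential. Each cross-section of the beam solves the two-dimensional equation, which is subcritical, and each one crosses the origin at its own time. We may therefore prescribe the amplitude $A(t,x_2,x_3)$ seen by $U_0$ at will. We choose $A$ to act as a strong lens, after which the solution disperses.

Some ingredients of this step are known. Quadratic phases force scattering by Cazenave and Weissler \cite{CW}, and short strong potentials are used to imprint phases in bilinear control \cite{DN}. We treat the fast phase as an extra variable, as in \cite{JMR}; see \cite{CDS} for multiphase expansions for \eqref{NLS}.

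We then shrink this solution to scale $1/N$ and place it on the torus, in the spirit of the Euclidean profiles of \cite{IP}. Once it has dispersed it is essentially a free wave. If $N$ is chosen from a continued fraction expansion, a Weyl sum estimate shows that this wave does not refocus.

On a rational torus, the difference between the values of $u$ one period apart is purely nonlinear. Differences of high order are therefore smaller than any given power of $\eta$, and the future of $u$ can be extrapolated from finitely many periods of its past.

\subsection{Organization of the paper}

Section \ref{sec:lin} collects the linear estimates. Section \ref{sec:nonlin} contains the constructions and the proofs of the four theorems. The Appendix records derivative bounds for $S$ and some standard facts about Schwartz solutions.

\subsection{Notation}

We write $x=(x_1,x')\in\R\times\R^2$, and $\Delta'$ is the Laplacian in $x'$. The residual of a function $V$ is
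\[
\Res(V)=i\p_tV+\Delta V-F(V).
\]
We fix a smooth radial cut-off $0\le\chi\le1$, equal to $1$ for $|x|\le2$ and to $0$ for $|x|\ge3$. The space $C_b^\infty$ consists of functions all of whose derivatives are bounded. We put $\T_N=\R^3/N\mathcal L$, and $\Sw(\T_N)$ denotes $C^\infty(\T_N)$ with the norms $H^k$. A family depending on a large parameter $n$ is \emph{negligible} if each of its seminorms is $O(n^{-m})$ for every $m$. The distance to the nearest integer is $\|\cdot\|_{\R/\Z}$. Implicit constants never depend on the large parameter under discussion.

\section{Linear estimates}\label{sec:lin}

\subsection{Estimates with a fast phase}

Let $\theta\in\mathbb S^1=\R/2\pi\Z$ and $M\ge1$. The function $u(t,x)=\mathcal U(t,x,Mx_1-M^2t)$ solves \eqref{NLS} whenever $\mathcal U(t,x,\theta)$ solves
\begin{equation}\label{lift}
(i\p_t+L)\,\mathcal U=F(\mathcal U),\qquad L=\Delta+2M\p_1\p_\theta+M^2(\p_\theta^2-i\p_\theta).
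\end{equation}
On the mode $e^{ij\theta}$ the operator $L$ equals $\Delta+2ijM\p_1+M^2(j-j^2)$. So $e^{itL}$ acts on this mode as $e^{it\Delta}$ followed by a translation by $2jMt$ in $x_1$ and a constant phase. It is unitary on every $H^k(\R^3\times\mathbb S^1)$. We put $Y=H^3(\R^3\times\mathbb S^1)$, which embeds in $L^\infty$.

\begin{lemma}\label{lem:fast}
The following hold uniformly in $M$.
\begin{enumerate}
\item[(i)] $\|e^{itL}f\|_{L^q(\R;L^\infty)}\les\|f\|_Y$.
\item[(ii)] Let $j\ne0$, let $I\subset[-3,0]$ be an interval, and let $H(t)$, $t\in I$, range in a bounded subset of $\Sw(\R^3)$. Then $\big\|\int_Ie^{-itL}\big(H(t)e^{ij\theta}\big)\,dt\big\|_{H^k}\les_{j,k}M^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Strichartz and Sobolev inequalities give $\|e^{it\Delta}f_j\|_{L^q_tL^\infty_x}\les\|f_j\|_{H^2(\R^3)}$ for each mode. Since $\sum_j\|f_j\|_{H^2}\les\|f\|_Y$, (i) follows.

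For (ii), expand the square of the norm as a double integral in $t,t'$. The integrand is the inner product of two functions from a bounded subset of $\Sw$, translated against each other by $2jM(t-t')$. It is $O(\jb{M(t-t')}^{-2})$, so the integral is $O(M^{-1})$.
\end{proof}

\subsection{Weyl sums on irrational tori}

Let $\T$ be an irrational torus of dimension three. We fix
\[
\eps=0.001,\qquad\delta_1=0.163,\qquad\delta=\delta_1-3\eps=0.16,
\]
and note that $\delta-2a=\frac2{325}>\frac1{200}$. Let $\varphi\in C_c^\infty([-1,1]^3)$ be real and equal to $1$ near the origin, and set
\[
W_P(t,\xi)=\sum_{n\in\Z^3}\varphi(n/P)\,e^{i(n\cdot\xi-t\,n\cdot\Gamma n)}.
\]

\begin{lemma}\label{lem:weyl}
There is a sequence $P\to\infty$ along which $\sup_\xi|W_P(t,\xi)|\le P^{3-\delta_1}$ for $P^{-3/2}\le|t|\le P^{1/100}$.
\end{lemma}

\begin{proof}
Fix $i,j$ such that $\vartheta=\Gamma_{ij}/\Gamma_{11}$ is irrational. Choose $P$ so that $P^{2/3}$ is the denominator of a convergent of $\vartheta$. The best approximation property of convergents gives
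\begin{equation}\label{cf}
\|m\vartheta\|_{\R/\Z}\ge\tfrac12P^{-2/3}\qquad\text{for integers }0<|m|<P^{2/3}.
\end{equation}
Suppose that $P$ is large and $|W_P(t,\xi)|>P^{3-\delta_1}$. We have
\[
|W_P|^2\le\sum_{|h|_\infty\le2P}\Big|\sum_n\varphi\big(\tfrac{n+h}P\big)\varphi\big(\tfrac nP\big)e^{-2it\,n\cdot\Gamma h}\Big|.
\]
The inner sum is $O(P^3)$. By Poisson summation it is $O(P^{-10})$ unless
\begin{equation}\label{major}
\big\|\tfrac t\pi(\Gamma h)_l\big\|_{\R/\Z}\le P^{-1+\eps}\qquad\text{for }l=1,2,3.
\end{equation}
So \eqref{major} holds for $\gtrsim P^{3-2\delta_1}$ vectors $h$. In each coordinate direction, some line contains $\gtrsim P^{1-2\delta_1}$ of them, and two of these are at distance $\les P^{2\delta_1}$. Subtracting, we find integers $1\le h_1,h_i\les P^{2\delta_1}$ and $m_1,m_2$ with
\[
\tfrac t\pi h_1\Gamma_{11}=m_1+O(P^{-1+\eps}),\qquad\tfrac t\pi h_i\Gamma_{ij}=m_2+O(P^{-1+\eps}).
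\]

Suppose $m_1\ne0$. Eliminating $t$ gives
\[
|h_im_1\vartheta-h_1m_2|\les P^{2\delta_1-1+\eps}=P^{-0.673},\qquad0<|h_im_1|\les P^{4\delta_1+1/100}=P^{0.662}.
\]
This contradicts \eqref{cf}.

Suppose $m_1=0$. Then $P^{-3/2}\le|t|\les P^{-1+\eps}$. Along a line in the first direction, $\frac t\pi(\Gamma h)_1$ is an arithmetic progression with step comparable to $|t|$. The number of points of this line that satisfy \eqref{major} is therefore
\[
\les(1+P|t|)\big(1+P^{-1+\eps}/|t|\big)\les P^{1/2+2\eps}.
\]
This is much smaller than $P^{1-2\delta_1}$, again a contradiction.
\end{proof}

\subsection{Concentrated free waves}

On the torus we always take $N=P^{1/(1+\eps)}$, with $P$ from Lemma \ref{lem:weyl}.

\begin{lemma}\label{lem:free}
Let $\psi=\psi_N$ be bounded in $L^1(\T_N)$ and in every $H^k(\T_N)$, and let $z=e^{it\Delta}\psi$.
\begin{enumerate}
\item[(i)] For $N^{1/2}\le|t|\le N^{2+1/100}$ we have $\|z(t)\|_{L^\infty}\les N^{-\delta}$ and $\|z(t)\|_{W^{2,\infty}}\les N^{2\eps-\delta}$.
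\item[(ii)] Let $V_1,V_2$ range in a bounded subset of $C^\infty([-T,0]\times\T)$, with $V_1$ of mean zero at each time. For $t_1,t\in[-N^2T,0]$,
\[
\Big\|N^{-2}\int_{t_1}^te^{i(t-t')\Delta}\Big[V_1\big(\tfrac{t'}{N^2},\tfrac\cdot N\big)z(t')+V_2\big(\tfrac{t'}{N^2},\tfrac\cdot N\big)\bar z(t')\Big]dt'\Big\|_{H^2(\T_N)}\les N^{-1/5}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=\sum_{k\in\mathcal L^*}c_ke^{i(k\cdot x/N-|k|^2t/N^2)}$, with $k=\sum n_lk_l$. The $L^1$ bound gives $|c_k|\les N^{-3}$. Multiplying $c_k$ by $\varphi(n/P)$ only affects frequencies $|k|/N\gtrsim N^\eps$, so it changes $z$ by a negligible amount. We make this truncation.

The truncated propagator has a kernel bounded by $CN^{-3}\sup_\xi|W_P(t/N^2,\xi)|\les N^{-3}P^{3-\delta_1}\le N^{-\delta}$. This gives the first bound in (i). The second follows from Bernstein's inequality.

For (ii), use the time variable $t'/N^2$ and expand $V_1,V_2$ in Fourier modes $m\in\mathcal L^*$. The coefficients decay rapidly in $m$. For fixed $m$, different $k$ give orthogonal outputs. The time integral has frequency $2k\cdot m+|m|^2$, with $m\ne0$, in the case of $V_1$, and $|m-k|^2+|k|^2$ in the case of $V_2$.

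Where this frequency exceeds $N^{1/2}$ in absolute value, one integration by parts gains $N^{-1/2}$. The remaining $k$ lie in a slab of width $O(N^{1/2})$, so there are $O(P^2N^{1/2})$ of them. Their contribution in $L^2(\T_N)$ is $\les(N^3N^{-6}P^2N^{1/2})^{1/2}=N^{-1/4+\eps}$. Two derivatives cost at most $N^{2\eps}\jb m^2$. Summing in $m$ proves (ii).
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlin}

\subsection{Choice of parameters}

The parameters are fixed in the order
\[
1\ll\Lambda\ll\rho\ll\tau^{-1}\ll M\ll N.
\]
The lens has strength $\Lambda$, aperture $\rho$ and duration $\tau$. The beam has frequency $M$, and $1/N$ is the scale of the singular solution. We place the singularity at $(t,x)=(0,0)$.

\subsection{Solving backward in time}

Let $X$ be $\R^3$, or $\T_N$ with $N$ large, and let $0<T\le1$. We call $V$ \emph{admissible} on $[-T,0)\times X$ if
\[
V=\chi S+R,\qquad R\in C_b^\infty([-T,0]\times X),\qquad\Res(V)\in C^\infty([-T,0];\Sw(X)),
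\]
and $\Res(V)=0$ for $|x|\le1$.

\begin{lemma}\label{lem:back}
Let $V$ be admissible.
\begin{enumerate}
\item[(a)] There are $T'\in(0,T]$ and $w\in C^\infty([-T',0];\Sw(X))$ such that $V+w$ solves \eqref{NLS} on $[-T',0)$.
\item[(b)] Let $V$, and possibly $X$, depend on a large parameter $n$, with $\|R\|_{L^\infty}\les1$. Assume one of the following:
\begin{enumerate}
\item[(b1)] every seminorm of $R$ is $O(1)$, and every seminorm of $\Res(V)$ is $O(n^{-a})$;
\item[(b2)] every seminorm of $R$ grows at most polynomially in $n$, and $\Res(V)$ is negligible.
\end{enumerate}
Then $T'=T$ for large $n$. Every seminorm of $w$ is $O(n^{-a})$ in case (b1), and $w$ is negligible in case (b2).
\end{enumerate}
\end{lemma}

\begin{proof}
In case (b), we call a family \emph{small} if it satisfies the bounds assumed for $\Res(V)$.

\emph{Step 1: a flat residual.} By Lemma \ref{lem:S}, $V$ is smooth up to $t=0$ away from $x=0$. Solve
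\[
i\p_tz=-\Delta z+F(V+z)-F(V)-\Res(V)
\]
by a formal series $\sum_{j\ge1}t^jz_j(x)$. Each $z_j$ is a polynomial in the derivatives of $V$ and $\Res(V)$ at $t=0$ and their conjugates, and every monomial contains a factor coming from $\Res(V)$. Hence $z_j\in\Sw(X)$ vanishes for $|x|\le1$, and it is small in case (b).

Put $z=\sum_j\chi(t/\sigma_j)t^jz_j$. We choose $\sigma_j\downarrow0$, independently of $n$, so that the seminorms of order less than $j$ of the $j$-th term are at most $2^{-j}$. In case (b1) we require $2^{-j}n^{-a}$ instead, and in case (b2) we require $2^{-j}n^{-j}$. Then $E=\Res(V+z)$ belongs to $C^\infty([-T,0];\Sw)$ and vanishes to infinite order at $t=0$. In case (b), $z$ and $E$ are small. By Taylor's formula, every spatial seminorm of $E(t)$ is $O(|t|^m)$ for all $m$, with small constants in case (b). We rename $V+z$ as $V$.

\emph{Step 2: energy estimates.} For $t_0<0$ close to $0$, solve
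\[
(i\p_t+\Delta)w=F(V+w)-F(V)-E,\qquad w(t_0)=0,
\]
backward in time, as long as $\|w\|_{L^\infty}\le1$. By Lemma \ref{lem:S} we have $\|V\|_{L^\infty}^q\les|t|^{-1}$. Expand $F(V+w)-F(V)$ in monomials, separate the terms in which no derivative falls on $V$, and use \eqref{moser}. This gives
\[
\Big|\frac d{dt}\|w\|_{H^k}\Big|\le\frac{C_k}{|t|}\|w\|_{H^k}+\frac{B_k}{|t|^{C_k}}\|w\|_{H^{k-1}}+\|E\|_{H^k}.
\]
Here $B_0=0$ and $C_k$ is independent of $n$. The constant $B_k$ is bounded in case (b1) and polynomially bounded in case (b2). Therefore
\[
\|w(t)\|_{H^k}\le\int_t^{t_0}\Big|\frac t{t'}\Big|^{C_k}\Big(\frac{B_k}{|t'|^{C_k}}\|w(t')\|_{H^{k-1}}+\|E(t')\|_{H^k}\Big)dt'.
\]
Induction on $k$ yields $\|w(t)\|_{H^k}=O(|t|^m)$ for all $k$ and $m$, uniformly in $t_0$, with small constants in case (b). The case $k=2$ improves the assumption $\|w\|_{L^\infty}\le1$. It does so on a short interval in case (a), and on all of $[-T,t_0]$ for large $n$ in case (b).

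When $X=\R^3$, the function $x^\gamma w$ satisfies the same inequalities, with an additional source $[\Delta,x^\gamma]w$ of lower weight. Induction on $|\gamma|$ gives the same bounds in all Schwartz seminorms. Time derivatives are estimated from the equation. Finally, let $t_0\uparrow0$ along a subsequence and use the Arzel\`a--Ascoli theorem. The sum of $z$ and the limit is the required correction.
\end{proof}

Away from the singular time we use a stability statement that is uniform in $M$. For functions independent of $\theta$, it is a statement about \eqref{NLS} in $H^3(\R^3)$.

\begin{lemma}\label{lem:stab}
Let $I=(-\infty,t_0]$, $\mathcal V\in C(I;Y)$ and $\mathcal U_0\in Y$. Suppose
\[
\int_I\|\mathcal V\|_{W^{3,\infty}}^q\,dt\le B,\qquad\|\mathcal U_0-\mathcal V(t_0)\|_Y+\|(i\p_t+L)\mathcal V-F(\mathcal V)\|_{L^1(I;Y)}\le\nu.
\]
If $\nu$ is small in terms of $B$, then the solution of \eqref{lift} with $\mathcal U(t_0)=\mathcal U_0$ exists on $I$, and
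\[
\|\mathcal U-\mathcal V\|_{L^\infty(I;Y)}+\|\mathcal U-\mathcal V\|_{L^q(I;L^\infty)}\les_B\nu.
\]
\end{lemma}

\begin{proof}
Let $w=\mathcal U-\mathcal V$. As long as $\int\|w\|_{L^\infty}^q\le1$, estimate \eqref{diff} and Gronwall's inequality give $\|w\|_Y\les_B\nu$. The source in the equation for $w$ is then $O_B(\nu)$ in $L^1Y$. Lemma \ref{lem:fast}(i) and Minkowski's inequality give $\|w\|_{L^qL^\infty}\les_B\nu$, which closes the bootstrap.
\end{proof}

Apply Lemma \ref{lem:back}(a) to $V=\chi S$. The symmetry $u\mapsto\lambda^{a-2i\Omega}u(\lambda^2t,\lambda x)$ fixes $S$. After rescaling we obtain a solution $U_0$ on $[-1,0)\times\R^3$ with
\begin{equation}\label{U0}
U_0-\chi S\in C^\infty([-1,0];\Sw).
\end{equation}

\subsection{The averaged equation}

The average effect of a fast wave of amplitude $A$ on a slow wave $v$ is
\[
G(v,A)=\frac1{2\pi}\int_0^{2\pi}F(v+Ae^{i\theta})\,d\theta=\sum_{j=0}^{13}\binom{14}j\binom{13}j|A|^{2j}|v|^{q-2j}v.
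\]
The term $j=0$ is $F(v)$, and the term $j=13$ is $14|A|^qv$.

\begin{proposition}\label{prop:lens}
There is $A=A(t,x')\in C_c^\infty((-2,-1)\times\R^2)$ such that the solution of
\begin{equation}\label{avg}
i\p_tv+\Delta v=G(v,A),\qquad v=U_0\ \text{ on }[-1,0),
\end{equation}
exists for all $t<0$, and $e^{-it\Delta}v(t)$ is bounded in $\Sw$ for $t\le-\frac12$.
\end{proposition}

\begin{proof}
Call a Schwartz datum \emph{good} if its solution of \eqref{NLS} is global backward in time, with $\int\|u\|_{L^\infty}^q\,dt<\infty$. By Lemmas \ref{lem:pers} and \ref{lem:stab}, every Schwartz datum sufficiently close in $H^3$ to a good one is good. Let $f=U_0(-1)$.

\emph{Step 1: $f_\Lambda=e^{-i\Lambda|x'|^2}f$ is good for large $\Lambda$.} For $t\le0$ put $\ell=1-4\Lambda t$ and
\[
u(t,x)=\ell^{-1}e^{-i\Lambda|x'|^2/\ell}\,y(t,x_1,x'/\ell).
\]
Equation \eqref{NLS} with $u(0)=f_\Lambda$ becomes
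\[
i\p_ty+\p_1^2y+\ell^{-2}\Delta'y=\ell^{-q}F(y),\qquad y(0)=f.
\]
Since $\int_{-\infty}^0\ell^{-q}dt=O(\Lambda^{-1})$, the function $y$ stays bounded in $H^2$ when $\Lambda$ is large. Then $\|u\|_{L^\infty}\les\ell^{-1}$. We fix such a $\Lambda$.

\emph{Step 2: a compactly supported phase.} Choose $\Phi\in2\pi\Z$ with $1\le\Phi-9\Lambda\rho^2\le8$, and let
\[
h(x')=(\Phi-\Lambda|x'|^2)^{1/q}\chi(x'/\rho)\in C_c^\infty(\R^2).
\]
Then $e^{ih^q}f=f_\Lambda$ for $|x'|\le2\rho$, and the derivatives of $h^q$ are polynomially bounded in $\rho$. As $f$ is Schwartz, $e^{ih^q}f\to f_\Lambda$ in $H^3$ when $\rho\to\infty$. We fix $\rho$ so that $e^{ih^q}f$ is good.

\emph{Step 3: a short pulse.} Take a real $\zeta\in C_c^\infty(0,1)$ with $14\int\zeta^q=1$, and set
\[
A(t,x')=\tau^{-1/q}\zeta(\sigma)h(x'),\qquad\sigma=(-1-t)/\tau.
\]
For $0\le\sigma\le1$, equation \eqref{avg} reads
\[
-i\p_\sigma v+\tau\Delta v=14\zeta^qh^qv+\sum_{j=0}^{12}\binom{14}j\binom{13}j\tau^{1-j/13}(\zeta h)^{2j}|v|^{q-2j}v.
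\]
The function $\exp\big(14ih^q\int_0^\sigma\zeta^q\big)f$ solves this equation up to $O(\tau^{1/13})$ in $H^3$. By the $H^3$ energy estimate, $v$ exists up to $\sigma=1$ for small $\tau$, and $v|_{\sigma=1}\to e^{ih^q}f$ in $H^3$ as $\tau\to0$. It remains Schwartz, because the coefficients belong to $C_b^\infty$. So $v|_{\sigma=1}$ is good for some $\tau<1$. At earlier times $A=0$, and Lemma \ref{lem:pers} completes the proof.
\end{proof}

\subsection{A singular solution that scatters in the past}

We now realize the potential of Proposition \ref{prop:lens} within the unforced equation.

\begin{proposition}\label{prop:U}
There is a Schwartz solution $U$ of \eqref{NLS} on $(-\infty,0)\times\R^3$ that scatters in the past and satisfies $U-\chi S\in C^\infty([-\frac12,0];\Sw)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the beam.} For each $s\in\R$, let $b(t,s,x')$ solve the two-dimensional problem
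\begin{equation}\label{beam}
i\p_tb+\Delta'b=F(b),\qquad b(-s/2,s,x')=A(-s/2,x').
\end{equation}
For $p>3$, every $H^1$ solution of the defocusing equation in $\R^2$ is global, and its global Strichartz norms at the $H^1$ level are bounded in terms of the $H^1$ norm of the datum \cite{Nak,CGT}. By the Sobolev embedding, $\int_\R\|b(t,s,\cdot)\|_{L^\infty}^qdt$ is bounded uniformly in $s$.

By Lemma \ref{lem:pers}, $e^{-it\Delta'}b(t,s,\cdot)$ is bounded in $\Sw(\R^2)$ and $|b|\les\jb t^{-1}$, uniformly in $s$. The function $b$ is smooth in $s$, by smooth dependence on the data, and vanishes unless $2\le s\le4$. Estimate \eqref{moser} in the variables $(s,x')$ and Gronwall's inequality then bound $b(t)$ in every $H^k(\R^3)$, uniformly in $t$. Thus
\begin{equation}\label{bbound}
e^{-it\Delta'}b(t)\text{ is bounded in }\Sw(\R^3_{s,x'}),\qquad b(t,-2t,x')=A(t,x').
\end{equation}

Put $\beta(t,x)=b(t,x_1/M-2t,x')$. A direct computation gives
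\begin{equation}\label{beta}
(i\p_t+L)(\beta e^{i\theta})=\big(i\p_tb+\Delta'b+M^{-2}\p_s^2b\big)e^{i\theta}.
\end{equation}
The substitution $s=x_1/M-2t$ multiplies $H^k$ norms by at most $M^{1/2}$.

\emph{Step 2: the interval $[-\frac12,0)$.} Solve $i\p_tb^M+\Delta'b^M+M^{-2}\p_s^2b^M=F(b^M)$ on $[-\frac12,0]$ by a formal series $b+\sum_{j\ge1}M^{-2j}b_j$, with $b_j=0$ at $t=0$. Each $b_j$ solves a linear equation in which $s$ is a parameter. It is Schwartz and supported in $2\le s\le4$. Truncate the series at an order that tends to infinity sufficiently slowly with $M$. We obtain $b^M=b+O(M^{-2})$ in $C^\infty([-\frac12,0];\Sw)$, with a negligible residual. Let
\[
V=U_0+b^M(t,x_1/M-2t,x')\,e^{i(Mx_1-M^2t)}.
\]
The second term is uniformly bounded and supported in $M\le x_1\le4M$, where $U_0$ is negligible by \eqref{U0}. So Lemma \ref{lem:back}(b2) applies. It gives a solution $U=V+w$ on $[-\frac12,0)$, with $w$ negligible.

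At $t=-\frac12$, this solution is the restriction to $\theta=Mx_1-M^2t$ of $\mathcal U_0=U_0+w+b^Me^{i\theta}$. We have
\begin{equation}\label{init}
\big\|\mathcal U_0-(v+\beta e^{i\theta})(-\tfrac12)\big\|_Y\les M^{-3/2}.
\end{equation}

\emph{Step 3: an approximate solution for $t\le-\frac12$.} Let $t_2=-M^{1/2}$. For $t\le t_2$ we replace $b(t)$ by the free wave $e^{i(t-t_2)(\Delta'+M^{-2}\p_s^2)}b(t_2)$, and we change $\beta$ accordingly. Use \eqref{bbound}, the dispersive estimate in $x'$ and the Sobolev embedding in $s$. For all $t\le-\frac12$ they give
\[
\|\beta\|_{W^{3,\infty}}\les\jb t^{-1},\qquad\|\beta\|_{H^3}\les M^{1/2}.
\]
Proposition \ref{prop:lens} gives $\|v\|_{W^{3,\infty}}\les\jb t^{-3/2}$ and $\|\jb xv\|_{H^3}\les\jb t$. We estimate the residual $\mathcal E$ of $v+\beta e^{i\theta}$ in \eqref{lift} on three intervals.

For $t\le t_2$ we have $\mathcal E=F(v)-F(v+\beta e^{i\theta})$. Hence $\|\mathcal E\|_Y\les M^{1/2}|t|^{-q}$, and its integral is $O(M^{-12})$.

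For $t_2\le t\le-3$, identity \eqref{beta} gives
\[
\mathcal E=M^{-2}(\p_s^2b)e^{i\theta}+F(v)+F(\beta e^{i\theta})-F(v+\beta e^{i\theta}).
\]
The first term is $O(M^{-3/2})$ in $Y$, on an interval of length at most $M^{1/2}$. Every other monomial contains both $v$ and $\beta$, up to conjugation. On the support of $\beta$ we have $|x_1|\ge\frac23M|t|$, and the $H^3$ norm of $v$ on that region is $O(M^{-1})$. The other factors decay in $W^{3,\infty}$. So this interval contributes $O(M^{-1})$ in $L^1Y$.

For $-3\le t\le-\frac12$, write $F(v+\beta e^{i\theta})-F(\beta e^{i\theta})=\sum_jH_je^{ij\theta}$. The sum is finite and $H_0=G(v,\beta)$. Each monomial contains $v$ or $\bar v$, so the $H_j$ are bounded in $\Sw$ uniformly in $M$. We have
\[
\mathcal E=M^{-2}(\p_s^2b)e^{i\theta}+\big[G(v,A)-G(v,\beta)\big]-\sum_{j\ne0}H_je^{ij\theta}.
\]
By \eqref{bbound}, $\beta-A$ and its spatial derivatives are $O(\jb{x_1}/M)$. Since $v$ is Schwartz, the bracket is $O(M^{-1})$ in $Y$. To remove the last sum, let $r$ solve
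\[
(i\p_t+L)r=\mathbf 1_{[-3,-1/2]}(t)\sum_{j\ne0}H_je^{ij\theta},\qquad r(-\tfrac12)=0.
\]
Lemma \ref{lem:fast} shows that $r=O(M^{-1/2})$ in $L^\infty H^6$ and in $L^qW^{3,\infty}$.

Set $\mathcal V=v+\beta e^{i\theta}+r$. By \eqref{diff}, adding $r$ changes the nonlinearity by $O(M^{-1/2})$ in $L^1Y$. So the residual of $\mathcal V$ is $O(M^{-1/2})$ in $L^1Y$, and $\int\|\mathcal V\|_{W^{3,\infty}}^qdt$ is bounded uniformly in $M$.

\emph{Step 4: conclusion.} Fix $M$ large. By \eqref{init} and Lemma \ref{lem:stab}, the solution $\mathcal U$ of \eqref{lift} with datum $\mathcal U_0$ exists for $t\le-\frac12$ and lies in $L^qL^\infty$. Its restriction to $\theta=Mx_1-M^2t$ is a bounded solution of \eqref{NLS}, continuous in $L^2$. Such solutions are unique, by the $L^2$ energy estimate. So it agrees with the Schwartz solution issued from $U(-\frac12)$. By Lemma \ref{lem:pers}, that solution is global backward in time and scatters in the past.
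\end{proof}

\subsection{Adding the background}

Let $g\in C_b^\infty([-T,0]\times\R^3)$ solve \eqref{NLS}. It may be Schwartz or periodic. We work at the scale of the singularity, and put
\[
g_N(t,x)=N^{-a}g(t/N^2,x/N),\qquad t_1=-N^{1/2}.
\]
Then $g_N$ is a solution, all its derivatives are $O(N^{-a})$, and $N^{-aq}=N^{-2}$. The weighted space $\Sigma$ is defined in the Appendix.

\begin{proposition}\label{prop:window}
For large $N$ there is a solution $g_N+y$ of \eqref{NLS} on $[t_1,0)\times\R^3$ such that $y-\chi S$ is bounded in $C^\infty([-\frac12,0];\Sw)$ uniformly in $N$. For $t_1\le t\le-\frac12$ and all $k,m$,
\begin{equation}\label{ybounds}
\|e^{-it\Delta}y\|_\Sigma\les1,\qquad\|y\|_{H^k}\les_k1,\qquad\|\jb x^my\|_{L^2}\les_m\jb t^m.
\end{equation}
\end{proposition}

\begin{proof}
On $[-\frac12,0)$ take $V=U+(1-\chi)g_N$. Its residual vanishes for $|x|\le2$. For $|x|\ge3$ it is a sum of monomials that contain both $U$ and $g_N$. Hence the residual is $O(N^{-a})$ in $C^\infty([-\frac12,0];\Sw)$. Lemma \ref{lem:back}(b1) gives a solution $g_N+y$ with $y=U-\chi g_N+w$, and $y(-\frac12)\to U(-\frac12)$ in $\Sw$ as $N\to\infty$.

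We continue $y$ backward by $(i\p_t+\Delta)y=H$, where $H=F(g_N+y)-F(g_N)$. By \eqref{diff},
\[
|H|\les\mu|y|,\qquad\|H\|_{H^k}\les_k\mu\|y\|_{H^k},\qquad\mu=N^{-2}+\|y\|_{L^\infty}^q.
\]
Let $Z(t)=\|e^{-it\Delta}y(t)\|_\Sigma$ and $Z_0=\sup_{t\le-1/2}\|e^{-it\Delta}U(t)\|_\Sigma$. For any fixed $t_*>1$, continuous dependence gives $y\to U$ in $C([-t_*,-\frac12];\Sigma)$. So $Z\le Z_0+1$ on this interval when $N$ is large.

For $t\le-t_*$, assume $Z\le Z_0+2$. Then \eqref{Sigma} gives $\mu\les N^{-2}+|t|^{-39}$ and $\|\jb x^2y\|_{L^2}\les t^2$. Hence
\[
|Z'|\les\|\jb x^2H\|_{L^2}+t^2\|H\|_{H^2}\les t^2\big(N^{-2}+|t|^{-39}\big).
\]
The integral of the right side over $[t_1,-t_*]$ is $O(N^{-1/2}+t_*^{-36})$. Taking $t_*$ large and then $N$ large closes the bootstrap.

Now $\int\mu\,dt\les1$, so Gronwall's inequality gives the $H^k$ bounds. Finally,
\[
\Big|\frac d{dt}\|\jb x^my\|_{L^2}\Big|\les\|\jb x^{m-1}\nabla y\|_{L^2}+\mu\|\jb x^my\|_{L^2}\les\|\jb x^my\|_{L^2}^{1-1/m}\|y\|_{H^m}^{1/m}+\mu\|\jb x^my\|_{L^2},
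\]
which gives the weighted bounds.
\end{proof}

To return to the original variables we apply $f\mapsto N^af(N^2t,Nx)$. This multiplies the $L^\infty$ norm by $N^a$ and the $H^s$ norm by $O(N^{s-s_c})$ for $s\ge0$. It sends $t_1$ to $-N^{-3/2}$ and $S$ to $N^{2i\Omega}S$. In particular it preserves collapse.

\subsection{Closing the estimates in the whole space}

\begin{proof}[Proof of Theorem \ref{th:R3}]
Translate $(T,x_0)$ to $(0,0)$ and take $y$ from Proposition \ref{prop:window}. For $t\le t_1$ let $z=e^{i(t-t_1)\Delta}y(t_1)$. By \eqref{ybounds}, $z$ is bounded in every $H^k$ and $\|z\|_{L^\infty}\les|t|^{-3/2}$. Interpolation gives $\|z\|_{W^{3,\infty}}\les|t|^{-7/5}\le N^{-a}$.

The residual of $g_N+z$ is $F(g_N)-F(g_N+z)$. In each monomial containing $g_N$, we put one such factor in $H^3$, where its norm is $O(N^{3/2-a})$. We put all other factors in $W^{3,\infty}$. This gives
\[
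\|\Res(g_N+z)\|_{H^3}\les N^{3/2-aq}|t|^{-7/5}+|t|^{-39}\les N^{-1/2}|t|^{-7/5}.
\]
Since $g$ scatters in the past, $\int\|g_N+z\|_{W^{3,\infty}}^qdt$ is bounded uniformly in $N$. By Lemma \ref{lem:stab}, the solution extends to $t\le t_1$ and equals $g_N+z+O(N^{-1/2})$ in $H^3$. It lies in $L^qL^\infty$, so it scatters in the past by Lemma \ref{lem:pers}. Its distance from $g_N$ is $O(N^{-1/2})$ in $L^\infty$ and $O(1)$ in $H^3$. Rescaling gives the stated bounds, because $a-\frac12<-\frac13$.

Letting $t\to-\infty$, we see that the incoming states of $u$ and $g$ differ by $O(N^{s-s_c})$ in $H^s$. By Lemma \ref{lem:pers}(ii), every Schwartz function is the incoming state of some $g$. This proves the density statement.
\end{proof}

\subsection{Closing the estimates on irrational tori}

\begin{proof}[Proof of Theorem \ref{th:irr}]
Translate $(T,x_0)$ to $(0,0)$, regard $g$ as a periodic function on $\R^3$, and take $y$ from Proposition \ref{prop:window}.

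\emph{Step 1: transfer to the torus.} By \eqref{ybounds} and interpolation, $y$ is negligible in the region $|x|\ge N^{2/3}$, in all Schwartz seminorms, for $t_1\le t\le0$. Therefore
\[
V=g_N+\chi(x/N^{2/3})\,y
\]
is a function on $\T_N$ whose residual is negligible and vanishes for $|x|\le1$. Lemma \ref{lem:back}(b2) gives a solution $u_N$ on $[-\frac12,0)\times\T_N$ that differs negligibly from $V$. It collapses at the origin.

On $[t_1,-\frac12]$ we have $\|V\|_{W^{k,\infty}}\les_kN^{-a}+\jb t^{-1}$, so $\int\|V\|^q_{W^{k,\infty}}dt\les_k1$. By \eqref{diff} and Gronwall's inequality, $u_N$ extends to this interval and $u_N-V$ remains negligible.

Let $\psi$ be the periodization of $e^{-it_1\Delta}y(t_1)$ over $N\mathcal L$, and let $z=e^{it\Delta}\psi$. Periodization commutes with the free flow, so $u_N(t_1)-g_N(t_1)-z(t_1)$ is negligible. In particular $\psi$ is bounded in every $H^k(\T_N)$. It is bounded in $L^1(\T_N)$ because $\Sigma\subset L^1(\R^3)$. Thus Lemma \ref{lem:free} applies to $z$.

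\emph{Step 2: proof of (ii).} Here $g=0$. Write $u_N=z+w$ on $[-N^{2+1/100},t_1]$. As long as $\|w\|_{L^\infty}\le N^{-\delta}$, Lemma \ref{lem:free}(i) and \eqref{diff} give
\[
\Big|\frac d{dt}\|w\|_{H^2}\Big|\les N^{q(2\eps-\delta)}\big(1+\|w\|_{H^2}\big)\le N^{-4}\big(1+\|w\|_{H^2}\big).
\]
Hence $\|w\|_{H^2}\les N^{-1}$ on the whole interval, and $\|u_N\|_{L^\infty}\les N^{-\delta}$. Then $\int\|u_N\|_{L^\infty}^qdt\les1$, so all $H^k$ norms stay bounded. Rescaling proves (ii), since $a-\delta<-\frac1{13}$.

\emph{Step 3: proof of (i).} The linearization of $F$ at $g$ is $f\mapsto P_1f+P_2\bar f$, where $P_1=14|g|^{26}$ and $P_2=13|g|^{24}g^2$. Let $\omega'$ be the spatial mean of $P_1$, with $\omega(t_1/N^2)=0$. On $[-N^2T,t_1]$ write
\[
u_N=g_N+\tilde z+w,\qquad\tilde z=e^{-i\omega(t/N^2)}z.
\]
Then $w(t_1)$ is negligible, and
\[
(i\p_t+\Delta)w=\big[F(g_N+\tilde z+w)-F(g_N+\tilde z)\big]+N^{-2}\big[V_1z+V_2\bar z\big]+E.
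\]
Here $V_1=(P_1-\omega')e^{-i\omega}$ and $V_2=P_2e^{i\omega}$ are evaluated at $(t/N^2,x/N)$. The term $E$ collects the monomials of $F(g_N+\tilde z)$ of degree at least two in $\tilde z$ and its conjugate.

By \eqref{moser} and Lemma \ref{lem:free}(i), $\|E\|_{H^2}\les N^{-a(q-1)-\delta}=N^{-2+a-\delta}$. The second bracket is covered by Lemma \ref{lem:free}(ii). As long as $\|w\|_{L^\infty}\le N^{-a}$, the first bracket is $O(N^{-2}\|w\|_{H^2})$ in $H^2$, by \eqref{diff}. Duhamel's formula gives
\[
\|w(t)\|_{H^2}\les N^{-1/5}+N^{a-\delta}+N^{-2}\int_t^{t_1}\|w(t')\|_{H^2}\,dt'.
\]
Thus $\|w\|_{H^2}\les N^{a-\delta}$. Since $\delta>2a$, this closes the bootstrap. After rescaling, $\|u-g\|_{L^\infty}\les N^{2a-\delta}$, which is at most $N^{-1/200}$ for large $N$. The $H^s$ bounds follow from $\|\tilde z+w\|_{H^2}\les1$.
\end{proof}

\subsection{Rational tori}

\begin{proof}[Proof of Theorem \ref{th:rat}]
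In this proof $\tau>0$ is a period of the free flow, so $e^{i\tau\Delta}=\mathrm{Id}$. The constants $T_0$ and $c<1$ are chosen below. Suppose that $u$ exists and $|u|\le\eta^{1/2}$ on $[0,T_*]$, where $T_0\le T_*\le\eta^{-c}$. By \eqref{moser}, for small $\eta$,
\begin{equation}\label{Hd}
\|u(t)\|_{H^d}\le\eta^{-K}e^{C\eta T_*}\le2\eta^{-K}\qquad(0\le t\le T_*).
\end{equation}

Define
\[
Df(t)=f(t+\tau)-f(t),\qquad d_k=\sup_{0\le t\le T_*-k\tau}\|D^ku(t)\|_{L^2}.
\]
Duhamel's formula over one period has no linear term. Applying $D^k$ to it gives
\[
D^{k+1}u(t)=-i\int_0^\tau e^{i(\tau-t')\Delta}\big(D^kF(u)\big)(t+t')\,dt'.
\]
By the discrete Leibniz rule, $D^kF(u)(t)$ is a sum of $p^k$ products of $p$ factors. Up to conjugation, the factors are $(D^{j_l}u)(t+m_l\tau)$, with $j_1+\dots+j_p=k$ and $0\le m_l\le k-j_l$.

Take $k=pj$. In each product some $j_l$ is at least $j$, and that factor has $L^2$ norm at most $2^kd_j$. Each of the other $p-1\ge2$ factors is bounded by $2^k\eta^{1/2}$. Therefore
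\[
d_{pj+1}\les_j\eta\,d_j.
\]
Let $\kappa_0=0$ and $\kappa_{n+1}=p\kappa_n+1$. Since $d_0\les1$, we obtain $d_{\kappa_n}\les_n\eta^n$ whenever $\kappa_n\tau\le T_*$.

Now fix an integer $n\ge K+2$, and set
\[
k=\kappa_n,\qquad T_0=k\tau,\qquad c=\frac1{4k}.
\]
The inequality $\|f\|_{L^\infty}\les\|f\|_{L^2}^{1/2}\|f\|_{H^d}^{1/2}$ and \eqref{Hd} give
\[
\|D^ku(t)\|_{L^\infty}\les\eta^{(n-K)/2}\le\eta\qquad(0\le t\le T_*-k\tau).
\]
For $0\le t\le\tau$ and $j<k$, the difference $D^ju(t)$ involves only times in $[0,T_0]$. So it is bounded by $2^j\eta$. Summing the $k$-th differences $k$ times, we find
\[
\|u(t+m\tau)\|_{L^\infty}\les(1+m)^k\eta\les\eta^{3/4}\qquad(0\le t\le\tau,\ t+m\tau\le T_*).
\]
For small $\eta$ this improves the assumption $|u|\le\eta^{1/2}$. By \eqref{Hd} and local well-posedness, a continuity argument reaches $T_*=\eta^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:iff}]
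Suppose that $\T$ is rational and admits silent blow-up. Apply Theorem \ref{th:rat} to $u_n$ on $[T_n-1-T_0,\,T_n-1]$. For large $n$ it extends $u_n$ smoothly past $T_n$, a contradiction.

Suppose that $\T$ is irrational, with $\Gamma_{ij}/\Gamma_{11}\notin\mathbb Q$. Choose three basis vectors of $\mathcal L^*$ that include $k_1,k_i,k_j$. They generate the frequency lattice of an irrational three-dimensional torus $\T'$. Functions on $\T'$ lift to functions on $\T$ with Fourier support in this sublattice. The lift commutes with $\Delta$ and $F$. It preserves $L^\infty$ norms and multiplies Sobolev norms by a fixed constant. Theorem \ref{th:irr}(ii) on $\T'$ therefore gives silent blow-up on $\T$, with $\eta=N^{-1/13}$, $T=N^{1/100}$ and $K=13d$.
\end{proof}

\section{Appendix}

\begin{lemma}\label{lem:S}
For all $j$ and $\alpha$ we have $|\p_t^j\p_x^\alpha S(t,x)|\les_{j,\alpha}(|t|^{1/2}+|x|)^{-a-|\alpha|-2j}$ for $t<0$. In particular, $S$ extends smoothly to $t=0$ away from $x=0$.
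\end{lemma}

\begin{proof}
With $r=|y|$, equation \eqref{profile} reads
\[
\big(r^2e^{ir^2/4}Q'\big)'=r^2e^{ir^2/4}\big(F(Q)-(\Omega+\tfrac{ia}2)Q\big).
\]
Since $Q$ is bounded, $Q'=O(r)$. The equation then shows that each derivative of $Q$ grows at most polynomially.

Let $R_J$ be the remainder after $J$ terms of the expansion in \eqref{profile}. Then $R_J=O(r^{-2J})$, and $R_J^{(n+1)}=O(r^{C_n})$ with $C_n$ independent of $J$. Interpolation on unit intervals gives $R_J^{(n)}=O(r^{C_n-2J/(n+1)})$. Taking $J$ large, we get $|\p^\alpha Q(y)|\les\jb y^{-a-|\alpha|}$. This is the case $j=0$. The bounds on time derivatives follow from \eqref{NLS}.
\end{proof}

If $w^{(l)}$ is a monomial of degree $l\ge1$ in $w$ and $\bar w$, the Gagliardo--Nirenberg inequalities give
\begin{equation}\label{moser}
\|w^{(l)}\|_{H^k}\les_{k,l}\|w\|_{L^\infty}^{l-1}\|w\|_{H^k}.
\end{equation}
This holds on every domain used in this paper, with constants independent of $N$ on $\T_N$. On $\R^d$ it also holds with $\dot H^k$ in place of $H^k$. Expanding the polynomial $F$, we deduce
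\begin{equation}\label{diff}
\|F(V+w)-F(V)\|_{H^k}\les_k\big(\|V\|_{W^{k,\infty}}+\|w\|_{L^\infty}\big)^q\|w\|_{H^k}.
\end{equation}
On $\R^3$ let $\|f\|_\Sigma=\|f\|_{H^2}+\|\jb x^2f\|_{L^2}$. Then $\Sigma\subset L^1\cap L^\infty$, and
\begin{equation}\label{Sigma}
\|e^{it\Delta}f\|_{L^\infty}\les\jb t^{-3/2}\|f\|_\Sigma,\qquad\|e^{it\Delta}f\|_\Sigma\les\|\jb x^2f\|_{L^2}+\jb t^2\|f\|_{H^2}.
\end{equation}

\begin{lemma}\label{lem:pers}
\begin{enumerate}
\item[(i)] Let $u$ be a Schwartz solution of \eqref{NLS} on $I\times\R^d$, $d=2,3$, with $t_0\in I$ and $\int_I\|u\|_{L^\infty}^qdt\le B$. Then $e^{-it\Delta}u(t)$ is bounded in $\Sw$ on $I$, in terms of $B$ and $e^{-it_0\Delta}u(t_0)$. Hence $\|u(t)\|_{W^{k,\infty}}\les_k\jb t^{-d/2}$. The solution extends past any finite endpoint of $I$, and $e^{-it\Delta}u(t)$ converges in $\Sw$ at any infinite endpoint.
\item[(ii)] Every $\phi\in\Sw(\R^3)$ is the incoming state of a Schwartz solution on some interval $(-\infty,T]$.
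\end{enumerate}
\end{lemma}

\begin{proof}
For $t\ne0$ we have
\[
e^{it\Delta}x^\alpha e^{-it\Delta}=e^{i|x|^2/4t}(2it\p)^\alpha e^{-i|x|^2/4t},
\]
and $F$ commutes with multiplication by functions of modulus one. Put $\|f\|_{(k)}=\|f\|_{H^k}+\||x|^kf\|_{L^2}$. Then \eqref{moser} gives
\begin{equation}\label{tame}
\|\p_t(e^{-it\Delta}u)\|_{(k)}\les_k\|u\|_{L^\infty}^q\|e^{-it\Delta}u\|_{(k)}.
\end{equation}
These norms define the topology of $\Sw$. So (i) follows from Gronwall's inequality and the dispersive estimate.

For (ii), solve forward from the datum $e^{it_n\Delta}\phi$ at time $t_n$, where $t_n\to-\infty$. By \eqref{tame} with $k=2$ and \eqref{Sigma}, there is $T<0$ such that $\|u(t)\|_{L^\infty}\les|t|^{-3/2}$ on $[t_n,T]$, uniformly in $n$. Then \eqref{tame} gives $\|e^{-it\Delta}u(t)-\phi\|_{(k)}\les_k|t|^{-38}$. A subsequence converges to the required solution.
\end{proof}

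\end{document}
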